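\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\mod}{\operatorname{mod}\nolimits}
\newcommand{\stmod}{\operatorname{\underline{mod}}\nolimits}
\newcommand{\sHom}{\operatorname{\underline{Hom}}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\rad}{\operatorname{rad}\nolimits}
\newcommand{\Sym}{\operatorname{Sym}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
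\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\Lambda}

\begin{document}
\title{Stable equivalences, blocks and repetitive algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field, $\la$ a finite dimensional
$k$-algebra and $\widehat\la$ its repetitive algebra. Happel \cite{H}
embedded the bounded derived category ${\bf D}^b(\la)$ into the stable
category $\stmod\widehat\la$. Happel, Keller and Reiten \cite{HKR} compared
the two categories for algebras of infinite global dimension, where the
embedding is not dense. It is then not clear how much of ${\bf D}^b(\la)$
the larger category remembers. The question arises already for the rank of
the Grothendieck group, that is, for the number $l(\la)$ of simple modules.

Behind this question stands the conjecture of Auslander and Reiten that
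stably equivalent algebras have the same number of non-projective simple
modules \cite[Conjecture (5)]{ARS}. Much of its interest comes from finite
groups. If $B$ is a block with abelian defect group and $b$ is its Brauer
correspondent, then Alperin's weight conjecture \cite{Al} predicts that
$l(B)=l(b)$. In several cases a stable equivalence between $B$ and $b$ has
long been known \cite{Pu,Ro1}, and the difficulty has been to deduce the
equality from it.

Our aim is to prove the Auslander--Reiten conjecture for a large class of
symmetric algebras, which contains all these Brauer correspondents. Say that
$A$ has an \emph{exact lift} if it is the reduction of a symmetric order in
characteristic zero whose symmetrizing form $\lambda$ satisfies
$\lambda\circ\partial=\lambda$ for some derivation $\partial$ of the generic
fibre. A graded order whose form has nonzero degree is an example. We prove
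that \emph{if $A$ is indecomposable and has an exact lift, then every algebra
stably equivalent to $A$ has exactly $l(A)$ non-projective simple modules}
(Theorem~\ref{main}). The characteristic of $k$ is arbitrary, and nothing is
assumed about the second algebra.

We show that every block with a nontrivial normal abelian defect group is
Morita equivalent to an algebra with an exact lift. Hence \emph{a block with
abelian defect group satisfies Alperin's weight conjecture as soon as it is
stably equivalent to its Brauer correspondent} (Theorem~\ref{blocks}). With
the stable equivalences of Puig and Rouquier, this proves the weight
conjecture and the equality of the numbers of ordinary characters in three
cases: blocks with defect group $C_p\times C_p$, blocks with abelian defect
group and freely acting inertial quotient, and principal blocks with abelian
defect group of rank two. The classification of finite simple groups is not
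used. The theorem also applies to the trivial extension of any algebra that
lifts to characteristic zero, and so to repetitive algebras. We do not prove
the Auslander--Reiten conjecture for all algebras.

Mart\'\i nez-Villa reduced the conjecture to selfinjective algebras
\cite{MV}. It is known in finite representation type (see \cite{ARS}) and
for special biserial algebras \cite{AZ}. For stable equivalences of Morita
type, Liu, Zhou and Zimmermann showed that it amounts to the invariance of
$\dim A/[A,A]$ \cite{LZZ}. Rouquier transported gradings along such
equivalences, with blocks in view \cite{Ro2}; we do not use this. Kessar and
Linckelmann deduced the weight conjecture from Rouquier's stable equivalence
for defect group $C_p\times C_p$ when $l(b)=1$ \cite{KeL}.

The proof has two main steps. The first computes the difference of the
numbers of simple modules as a contraction of tensors on a torus, cut open
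once into a square and once into a hexagon. Comparing the rotations of
orders $4$ and $6$ shows that the difference is zero in the ground field.
The contractions are modelled on the state sums of \cite{FHK}. The comparison
is an algebraic form of the genus one relation behind the $1/12$-axiom of
\cite{LS} and the congruences of \cite{Ch}, but no result of these papers is
needed. In characteristic $p$ the first step gives only a congruence. The
second step removes this defect by showing that any lift of $A$ carries the
second algebra and the stable equivalence along with it.

In section 1 we turn a stable equivalence given by a bimodule into a ring
extension, following \cite{DM}. Section 2 contains the identity on the
torus, and section 3 the lifting argument. In section 4 we pass to arbitrary
stable equivalences by means of simple-minded systems. Section 5 treats
blocks. In section 6 we return to repetitive algebras and state what our
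method gives when no lift is available.

\section{Preliminaries}

Algebras and modules over a field are finite dimensional, modules are left
modules, and equivalences are $k$-linear. We write $D$ for the duality over
the ground field and $A^e=A\otimes A^\op$. For an $A$-bimodule $X$, let
$[A,X]$ be the span of the elements $ax-xa$, and put
\[
h_A(X)=\dim X/[A,X],\qquad h(A)=h_A(A).
\]
A \emph{trace form} on $A$ is a linear form $\lambda$ with
$\lambda(xy)=\lambda(yx)$. It is \emph{symmetrizing} if the pairing
$\lambda(xy)$ is perfect. If $A$ has such a form, then $h(A)$ is the
dimension of the centre $Z(A)$.

Let $B$ be an algebra containing $A$ which is finitely generated projective
as a right $A$-module. Choose $x_j\in B$ and $\xi_j\in\Hom_{A^\op}(B,A)$ with
$\sum x_j\xi_j(b)=b$. The \emph{transfer} of a trace form $\lambda$ on $A$ is
\[
\lambda^B(b)=\sum_j\lambda(\xi_j(bx_j)).
\]
This is $\lambda$ applied to the Hattori--Stallings trace of left
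multiplication by $b$. So it is a trace form on $B$, independent of the
choices.

We use the following standard facts. Let $f\colon X\to Y$ be a map of
modules over a selfinjective algebra which is invertible in the stable
category. If $X$ has no nonzero projective summand, then $f$ is a split
monomorphism with projective cokernel. If $Y$ has none, then $f$ is a split
epimorphism with projective kernel. If $A$ is a selfinjective $k$-algebra,
then so is $A^e$. If $A$ has no simple block, then the bimodule $A$ has no
nonzero projective summand.

\begin{lemma}\label{projbim}
Let $A$ and $B$ be $k$-algebras, and let $X$ be an $A$-$B$-bimodule which is
projective over $B$. If $X\otimes_BL$ is projective for each simple
$B$-module $L$, then $X$ is a projective bimodule.
\end{lemma}

\begin{proof}
The simple right $A\otimes B^\op$-modules are the $L'\otimes L$, with $L'$ a
simple right $A$-module and $L$ a simple $B$-module. We have
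$\Tor_1^{A\otimes B^\op}(L'\otimes L,X)\cong\Tor_1^A(L',X\otimes_BL)=0$.
\end{proof}

Let $A\subseteq B$ be selfinjective $k$-algebras with the same unit and
without simple blocks. We call $A\subseteq B$ a \emph{stable extension} if
$K=B/A$ is a projective $A$-bimodule and $J=\Ker(B\otimes_AB\to B)$ is a
projective $B$-bimodule. In this case we have bimodule isomorphisms
\begin{equation}\label{split}
B\cong A\oplus K,\qquad B\otimes_AB\cong B\oplus J.
\end{equation}
The next result is essentially due to Dugas and Mart\'\i nez-Villa
\cite{DM}. It applies in particular to stable equivalences of Morita type in
the sense of \cite{Br}.

\begin{proposition}\label{ext}
Let $A$ and $B$ be selfinjective $k$-algebras without simple blocks. Let $N$
be an $A$-$B$-bimodule, projective on both sides, such that $N\otimes_B-$
induces an equivalence $\stmod B\to\stmod A$. Then $C=\End_{B^\op}(N)$ is
Morita equivalent to $B$, and $A\to C$ is a stable extension.
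\end{proposition}

\begin{proof}
No simple $B$-module is projective, so none is killed by $N\otimes_B-$.
Hence $N_B$ is a progenerator. The bimodule
$N^\vee=\Hom_{B^\op}(N,B)\cong D(N\otimes_BDB)$ is projective on both sides,
and $N^\vee\otimes_A-$ is left adjoint to $N\otimes_B-$. The adjunction
passes to the stable categories. Therefore the unit
$\eta\colon A\to N\otimes_BN^\vee=C$ and the counit
$\varepsilon\colon N^\vee\otimes_AN\to B$ become stable isomorphisms after
tensoring with any module.

The cone of $\eta$ in $\stmod A^e$ is represented by a bimodule $X$ which is
projective on the right, and $X\otimes_AL$ is the cone of $\eta\otimes L$.
By Lemma~\ref{projbim}, $X$ is projective. Thus $\eta$ is a split
monomorphism with projective cokernel. In the same way $\varepsilon$ is a
split epimorphism with projective kernel. Finally, the multiplication
$C\otimes_AC\to C$ is $N\otimes\varepsilon\otimes N^\vee$, and Morita
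equivalences preserve projective bimodules.
\end{proof}

The following count is a form of the criterion of \cite{LZZ}.

\begin{lemma}\label{count}
For a stable extension $A\subseteq B$ we have
\[
l(B)-l(A)=h_A(K)-h_B(J)=h(B)-h(A).
\]
\end{lemma}

\begin{proof}
Induction and restriction give maps between the Grothendieck groups of
projective modules, and their two composites have the same trace. By
(\ref{split}) these composites are $1+[K\otimes_A-]$ and $1+[J\otimes_B-]$.
For primitive idempotents $e$ and $f$, the trace of
$[(Ae\otimes fA)\otimes_A-]$ is $\dim fAe=h_A(Ae\otimes fA)$. Hence
$l(A)+h_A(K)=l(B)+h_B(J)$. The second equality follows from (\ref{split})
and the isomorphism
\begin{equation}\label{coinv}
(B\otimes_AB)/[B,B\otimes_AB]\cong B/[A,B],\qquad x\otimes y\mapsto yx.
\end{equation}
\end{proof}

\section{A square and a hexagon}

In this section $F$ is any field of characteristic different from $2$, and
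$A\subseteq B$ are $F$-algebras with the same unit. We assume that $B$ has a
symmetrizing form $\lambda$ such that
\begin{itemize}
\item[(i)] the restriction $\lambda|_A$ is a symmetrizing form on $A$;
\item[(ii)] $B/A$ is a projective $A$-bimodule;
\item[(iii)] $\lambda$ is the transfer of $\lambda|_A$.
\end{itemize}
Let $K\cong B/A$ be the orthogonal complement of $A$ for the pairing
$\lambda(XY)$. Then $B=A\oplus K$ as $A$-bimodules. Denote by
$E\colon B\to A$ the projection.

We write $a\otimes\bar a$ for $\sum_ia_i\otimes a_i^*$, where $(a_i)$ and
$(a_i^*)$ are dual bases of $A$. The letters $b,c,d,p_i,q_i$ denote
independent copies of this tensor. Whenever a letter and its barred version
occur in an expression, the sum is understood. For $x\in A$ and $X\in B$ we
have
\begin{equation}\label{cas}
\begin{gathered}
a\otimes\bar a=\bar a\otimes a,\qquad \lambda(Xa)\,\bar a=E(X),\\
xa\otimes\bar a=a\otimes\bar ax,\qquad ax\otimes\bar a=a\otimes x\bar a.
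\end{gathered}
\end{equation}
In particular the map $X\mapsto\bar aXa$ vanishes on $[A,B]$.

\begin{lemma}\label{uv}
There is a symmetric tensor $u\otimes v\in K\otimes K$, the sum again being
understood, such that for all $X,Y\in B$
\begin{gather}
X-E(X)=\lambda(bv\bar aX)\,au\bar b=au\,E(v\bar aX)=E(Xbv)\,u\bar b,
\label{proj}\\
\lambda(XY)=\lambda(Xa)\,\lambda(\bar aY)
+\lambda(Xau\bar b)\,\lambda(bv\bar aY).\label{cut}
\end{gather}
\end{lemma}

\begin{proof}
By Higman's criterion there is a linear map $\varphi\colon K\to K$ with
$X=a\,\varphi(\bar aXb)\,\bar b$ for all $X\in K$. Indeed, for the free
bimodule $A\otimes A$ one takes
$\varphi(x\otimes y)=\lambda(x)\lambda(y)\,1\otimes1$, and the property
passes to direct sums and summands. The pairing on $K$ is perfect, so
$\varphi(X)=\lambda(vX)u$ for a tensor $u\otimes v\in K\otimes K$. This
gives the first equality in (\ref{proj}) for $X\in K$. For $X\in A$ both
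sides vanish.

This equality says that $au\bar b\otimes bv\bar a$ is the tensor formed from
dual bases of $K$, which is symmetric. Its flip is
$av\bar b\otimes bu\bar a$. So $v\otimes u$ has the same property as
$u\otimes v$, and we replace $u\otimes v$ by the average of the two. The
other equalities in (\ref{proj}) follow by summing over $b$, respectively
$a$. For (\ref{cut}) write $Y=E(Y)+(Y-E(Y))$.
\end{proof}

Let $u_i\otimes v_i$ be independent copies of $u\otimes v$. Put
$\tau=\lambda(v\bar a\bar baub)$. For a $4$-linear form $f$ and a $6$-linear
form $g$ on $A$, put
\begin{align*}
Q(f)&=\lambda(u_1p_1u_2p_2v_1p_3v_2p_4)\,
 f(\bar p_1,\bar p_2,\bar p_3,\bar p_4),\\
H(g)&=\lambda(u_1q_1u_2q_3u_3q_5)\,\lambda(v_1q_4v_2q_6v_3q_2)\,
 g(\bar q_1,\dots,\bar q_6),\\
S(f)&=f\bigl(\bar p_1,\;aE(u_1p_1u_2),\;\bar p_3,\;\bar aE(v_1p_3v_2)\bigr).
\end{align*}
One may picture a graph on a torus whose edges are the tensors
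$u_i\otimes v_i$. For $Q$ it has one vertex and its complement is a square.
For $H$ it has two vertices and its complement is a hexagon. The variables
of $f$ and $g$ sit in the corners. Finally, let
$f_0(x_1,\dots,x_4)=\lambda(x_1x_2x_3x_4)$.

\begin{lemma}\label{rot}
The values $Q(f)$ and $H(g)$ do not change when the variables of $f$ and $g$
are permuted cyclically.
\end{lemma}

\begin{proof}
We use that $\lambda$ is a trace form and that $u\otimes v$ is symmetric.
The first factor of $Q(f)$ equals $\lambda(u_2p_2v_1p_3v_2p_4u_1p_1)$. Take
$(u_2,v_2)$ and $(v_1,u_1)$ as the new first and second pairs, and $p_{i+1}$
as the new $p_i$. This proves the claim for $Q$. The first two factors of
$H(g)$ equal
\[
\lambda(v_3q_2v_1q_4v_2q_6)\,\lambda(u_3q_5u_1q_1u_2q_3).
\]
Take $(v_3,u_3)$, $(v_1,u_1)$, $(v_2,u_2)$ as the new three pairs, and
$q_{i+1}$ as the new $q_i$.
\end{proof}

\begin{lemma}\label{flip}
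Put $f^\sharp(x_1,\dots,x_6)=f(x_1,x_2x_3,x_4,x_5x_6)$. Then
\begin{itemize}
\item[(a)] $Q(f)=H(f^\sharp)+S(f)$;
\item[(b)] $S(f_0)=\tau$;
\item[(c)] $S(f)=0$ if $f(x_1,\dots,x_4)=\lambda(\partial(x_1)x_2x_3x_4)$
for a linear map $\partial\colon A\to\rad A$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Apply (\ref{cut}) with $X=u_1p_1u_2p_2$ and $Y=v_1p_3v_2p_4$. In the
contribution of the first term, summing over $p_2$ and $p_4$ gives $S(f)$.
The contribution of the second term is
\begin{align*}
&\lambda(u_1p_1u_2\,p_2a\,u_3\bar b)\,\lambda(v_1p_3v_2\,p_4b\,v_3\bar a)\,
 f(\bar p_1,\bar p_2,\bar p_3,\bar p_4)\\
&\quad=\lambda(u_1p_1u_2p_2u_3\bar b)\,\lambda(v_1p_3v_2p_4v_3\bar a)\,
 f(\bar p_1,a\bar p_2,\bar p_3,b\bar p_4),
\end{align*}
by (\ref{cas}). This is $H(f^\sharp)$, with
$(q_1,\dots,q_6)=(p_1,\bar a,p_2,p_3,\bar b,p_4)$.

(b) Write $W=E(v_1p_3v_2)$. By (\ref{cas}) we have
\[
S(f_0)=\lambda\bigl(W\bar p_1\,aE(u_1p_1u_2\bar p_3)\bar a\bigr)
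=\lambda\bigl(\bar p_1\,aE(u_1p_1Wu_2\bar p_3)\bar a\bigr).
\]
Since $v_1\in K$, the last equality in (\ref{proj}) gives
$Wu_2\bar p_3=v_1$. Thus
$S(f_0)=\lambda(\bar a\bar p_1au_1p_1v_1)=\tau$.

(c) Here $S(f)$ is a sum of terms $\lambda(xay\bar a)$ with
$x=W\partial(\bar p_1)\in\rad A$ and $y\in A$. Such a term is the trace of
the nilpotent endomorphism $z\mapsto xzy$ of $A$.
\end{proof}

\begin{lemma}\label{trace}
We have $h(B)-h(A)=2\tau+Q(f_0)$ in $F$.
\end{lemma}

\begin{proof}
Put $\sum_jx_j\otimes y_j=1\otimes1+au\otimes v\bar a$. By (\ref{proj}) we
have $\sum x_jE(y_jX)=X$. Hence (iii) gives
\[
\lambda(X)=\sum\lambda(y_jXx_j)=\lambda\Bigl(X\sum x_jy_j\Bigr),
\]
so that $\sum x_jy_j=1$. The map $x\otimes y\mapsto xE(y\,-)$ is an
isomorphism of $B$-bimodules $B\otimes_AB\to\End_{A^\op}(B)$, and it sends
$\sum x_j\otimes y_j$ to the identity. So this element of $B\otimes_AB$
commutes with $B$.

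It follows that $X\mapsto\sum y_jXx_j$ induces a map
$B/[B,B]\to B/[A,B]$, and that this map is a section of the canonical
surjection. We obtain an idempotent endomorphism $1+\rho$ of rank $h(B)$ of
\[
B/[A,B]=A/[A,A]\oplus K/[A,K],\qquad\text{where }\rho(X)=v\bar aXau.
\]
We compute its trace. If an endomorphism of a vector space is written as
$X\mapsto\sum\xi_i(X)w_i$ with linear forms $\xi_i$, then its trace is
$\sum\xi_i(w_i)$.

The component of $\rho$ from $A/[A,A]$ to itself is
$X\mapsto\lambda(v\,\bar aXa\,ub)\,\bar b$. The linear forms occurring here
vanish on $[A,A]$, so its trace is $\tau$.

For $W\in B$, formulas (\ref{proj}) and (\ref{cas}) give, modulo $[A,K]$,
\[
W-E(W)=\lambda(dv_1\bar cW)\,cu_1\bar d
\equiv\lambda(dv_1\bar cW)\,\bar dcu_1
=\lambda(v_1\bar c\,\bar dWd)\,cu_1.
\]
The linear forms $W\mapsto\lambda(v_1\bar c\,\bar dWd)$ vanish on $[A,B]$.
Hence the identity of $K/[A,K]$ has trace
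$\lambda(v_1\bar c\bar dcu_1d)=\tau$. The component of $\rho$ from $K/[A,K]$
to itself has trace
\[
\lambda\bigl(v_1\bar c\,\bar d\,\rho(cu_1)\,d\bigr)
=\lambda(v_1\cdot\bar c\bar d\cdot v\cdot\bar ac\cdot u_1\cdot a\cdot u
\cdot d).
\]
This is $Q(f_0)$, because $u\otimes v$ is symmetric and
\[
\bar c\bar d\otimes\bar ac\otimes a\otimes d
=\lambda(\bar p_1\bar p_2\bar p_3\bar p_4)\,
p_1\otimes p_2\otimes p_3\otimes p_4.
\]
To check the last equality, pair both sides with
$x_1\otimes\dots\otimes x_4$; each gives $\lambda(x_1x_2x_3x_4)$.
Altogether the trace of $1+\rho$ is $h(A)+\tau+\tau+Q(f_0)$.
\end{proof}

\begin{theorem}\label{torus}
Assume in addition that $A$ has a derivation $\partial$ with
$\partial(A)\subseteq\rad A$ and $\lambda(\partial x)=\lambda(x)$ for all
$x\in A$. Then $h(B)=h(A)$ in $F$.
\end{theorem}

\begin{proof}
Let $f_1(x_1,\dots,x_4)=\lambda(\partial(x_1)x_2x_3x_4)$. By the Leibniz
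rule, the sum of the four cyclic permutations of $f_1$ is $f_0$. Likewise
the sum of the six cyclic permutations of $f_1^\sharp$ is $f_0^\sharp$.
Lemma~\ref{rot} gives
\[
4Q(f_1)=Q(f_0),\qquad 6H(f_1^\sharp)=H(f_0^\sharp),
\]
and Lemma~\ref{flip} gives
\[
Q(f_1)=H(f_1^\sharp),\qquad Q(f_0)=H(f_0^\sharp)+\tau.
\]
Therefore $3Q(f_0)=12Q(f_1)=2H(f_0^\sharp)=2Q(f_0)-2\tau$. So
$2\tau+Q(f_0)=0$, and we conclude by Lemma~\ref{trace}.
\end{proof}

\section{Lifting to characteristic zero}

Let $\cO$ be a complete discrete valuation ring with uniformizer $t$,
residue field $k$ and fraction field $F$ of characteristic zero. A
\emph{lift} of a $k$-algebra $A$ is an $\cO$-algebra $\wt A$, free of finite
rank, with $\wt A/t\wt A\cong A$. The ring $\cO$ is part of the data. We
write $A_F=F\otimes_\cO\wt A$, and use the same notation for other lifted
objects.

The lift is \emph{exact} if $\wt A$ has a symmetrizing form
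$\lambda\colon\wt A\to\cO$ and $A_F$ has an $F$-linear derivation $\partial$
with $\lambda\circ\partial=\lambda$. Suppose for instance that $\wt A$ is
$\mathbb Z$-graded and that $\lambda$ vanishes outside one degree $d\ne0$.
Then the lift is exact, with $\partial x=(i/d)x$ for $x$ of degree $i$.

If $e$ is an idempotent, then $\partial e=e\,\partial(e)+\partial(e)e$ and
$e\,\partial(e)e=0$. So for an exact lift we have
\begin{equation}\label{idem}
\lambda(e)=\lambda(\partial e)=2\lambda(e\,\partial(e)e)=0.
\end{equation}
Since idempotents lift, an algebra with an exact lift is symmetric and has
no simple block.

We first show that stable extensions can be lifted. The argument is the
obstruction calculus of \cite{Ge}, taken relative to $A$.

\begin{proposition}\label{lift}
Let $A\subseteq B$ be a stable extension and $\wt A$ a lift of $A$. Then $B$
has a lift $\wt B=\wt A\oplus\wt K$ containing $\wt A$ as a subalgebra, where
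$\wt K$ is a direct sum of bimodules $\wt Ae\otimes_\cO f\wt A$ with $e,f$
idempotents, and $\wt K/t\wt K\cong K$. The kernel $\wt J$ of
$\wt B\otimes_{\wt A}\wt B\to\wt B$ is a projective $\wt B$-bimodule with
$\wt J/t\wt J\cong J$.
\end{proposition}

\begin{proof}
Write $B=A\oplus K$. The bimodule $K$ is a direct sum of bimodules
$Ae\otimes fA$, and lifting the idempotents defines $\wt K$. Put
$M=\wt A\oplus\wt K$. For $n\ge1$ the tensor power $\wt K^{\otimes n}$ over
$\wt A$ is a projective bimodule. Hence
$\wt C^n=\Hom_{\wt A^e}(\wt K^{\otimes n},M)$ is free over $\cO$, and its
reduction is $C^n=\Hom_{A^e}(K^{\otimes n},B)$.

The $C^n$ are the terms of the normalized Hochschild complex of $B$ relative
to $A$. This complex is obtained by applying $\Hom_{B^e}(-,B)$ to the
normalized relative bar resolution. The terms
$B\otimes_AK^{\otimes n}\otimes_AB$ with $n\ge1$ form a projective resolution
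of $J$. Therefore
\[
H^3(C^\bullet)=\Ext^2_{B^e}(J,B)=0.
\]

An element $m\in\wt C^2$, together with the bimodule structure, defines a
unital product $M\otimes_{\wt A}M\to M$. Its associator vanishes when one of
the three arguments is in $\wt A$, so it is an element of $\wt C^3$. Start
with an $m$ lifting the product of $B$. Suppose that the associator is
$t^n\alpha$ with $n\ge1$. The five-term identity satisfied by the associator
of any product shows that $\alpha$ reduces to a cocycle in $C^3$, which is
then a coboundary. So after adding a suitable element of $t^n\wt C^2$ to $m$,
the associator is divisible by $t^{n+1}$. In the limit we obtain an
associative product on $M$. This defines $\wt B$.

The bimodule $\wt J$ is free over $\cO$ and reduces to the projective
bimodule $J$. By Nakayama's lemma and a comparison of ranks, it is
isomorphic to the projective $\wt B$-bimodule lifting $J$.
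\end{proof}

\begin{lemma}\label{form}
In the situation of Proposition~\ref{lift}, let $\lambda$ be a symmetrizing
form on $\wt A$ which vanishes on all idempotents. Then its transfer to
$\wt B$ extends $\lambda$ and is symmetrizing. The same holds with $k$, $A$,
$B$ in place of $\cO$, $\wt A$, $\wt B$.
\end{lemma}

\begin{proof}
Let $x\in\wt A$. A summand $\wt Ae\otimes f\wt A$ of $\wt B$ contributes
$\operatorname{tr}_\cO(x\,|\,\wt Ae)\,\lambda(f)=0$ to $\lambda^{\wt B}(x)$,
and the summand $\wt A$ contributes $\lambda(x)$. So the transfer extends
$\lambda$.

Nondegeneracy can be checked over $k$. Let $\theta\colon B\to DB$ be the map
of $B$-bimodules given by the reduced form. The composite
$A\to B\to DB\to DA$ is an isomorphism. The first and last maps are
invertible in $\stmod A^e$, since $K$ and $DK$ are projective. Hence the cone
$X$ of $\theta$ in $\stmod B^e$ is projective over $A^e$. By (\ref{split}),
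$X$ is a summand of $B\otimes_AX\otimes_AB$, so it is projective over $B^e$.
Thus $\theta$ is a stable isomorphism. As $B$ has no simple block, $\theta$
is injective, and hence bijective.
\end{proof}

\begin{theorem}\label{morita}
Let $A$ have an exact lift, and let $B$ be a selfinjective algebra without
simple blocks. Suppose that an $A$-$B$-bimodule, projective on both sides,
induces an equivalence $\stmod B\to\stmod A$. Then $B$ is symmetric,
$l(B)=l(A)$ and $\dim Z(B)=\dim Z(A)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{ext} we may assume that $A\subseteq B$ is a stable
extension. Lift it by Proposition~\ref{lift}. By (\ref{idem}) and
Lemma~\ref{form}, the algebra $B$ is symmetric and $A_F\subseteq B_F$
satisfies the conditions (i), (ii), (iii) of section 2.

In characteristic zero a derivation preserves the radical, and all
derivations of a semisimple algebra are inner. So after subtracting an inner
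derivation from $\partial$ we have $\partial(A_F)\subseteq\rad A_F$. This
does not change $\lambda\circ\partial$. Theorem~\ref{torus} now gives the
equality of integers $h(B_F)=h(A_F)$.

The bimodule $J_F$ is projective, hence injective since $B_F$ is symmetric.
So (\ref{split}) and (\ref{coinv}) hold over $F$, and we obtain
$h_{A_F}(K_F)=h_{B_F}(J_F)$. Since $\wt K$ and $\wt J$ are projective
bimodules, $\wt K/[\wt A,\wt K]$ and $\wt J/[\wt B,\wt J]$ are free over
$\cO$. Hence $h_A(K)=h_B(J)$, and Lemma~\ref{count} finishes the proof.
\end{proof}

\section{Arbitrary stable equivalences}

Let $A$ be selfinjective. A \emph{simple-minded system} in $\stmod A$ is a
finite set of objects $S_1,\dots,S_r$ such that
$\sHom(S_i,S_j)=\delta_{ij}k$ and every object is an iterated extension of
the $S_i$; see \cite{KoL,CKL}. We need to know that such a system is the
image of the simple modules of some algebra. This was proved in finite
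representation type in \cite{CKL}. Fushimi \cite{Fu} has recently proved a
general realization theorem for algebraic triangulated categories, using
positive dg models. We give a short proof along these lines of the statement
we need.

\begin{proposition}\label{sms}
Let $S_1,\dots,S_r$ be a simple-minded system in $\stmod A$. Then there are a
selfinjective algebra $B$ without simple blocks, with $l(B)=r$, and an
$A$-$B$-bimodule, projective on both sides, which induces an equivalence
$\stmod B\to\stmod A$.
\end{proposition}

\begin{proof}
Let $P$ be the direct sum of projective resolutions of the $S_i$, and let
$\cE$ be its dg endomorphism algebra. The projections $e_i$ onto the summands
span a subalgebra $R\cong k^r$. Choose an $R$-subbimodule $U$ of $\cE^1$
complementary to the coboundaries. Then
$\cE^+=R\oplus U\oplus\cE^{\ge2}$ is a dg subalgebra with
$H^0\cE^+=R$ and $H^n\cE^+=H^n\cE$ for $n\ge1$.

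Let $\cD$ be the triangulated subcategory of the derived category of $\cE^+$
generated by the right dg modules $L_i=e_i\cE^+$. We have
$\Hom(L_i,L_j)=\delta_{ij}k$, and there are no morphisms of negative degree
between the $L_i$. By \cite[Section 3.2]{RR}, their extension closure $\cH$
is the heart of a bounded t-structure on $\cD$, and it is a length category
with simple objects $L_1,\dots,L_r$. The derived tensor product with $P$ is
a triangle functor $\cD\to{\bf D}^b(A)$ sending $L_i$ to $S_i$. It restricts
to an exact functor $G\colon\cH\to\mod A$.

Composing with the canonical functor ${\bf D}^b(A)\to\stmod A$ of \cite{Ri},
we obtain maps
\[
\Hom_\cD(X,Y[n])\to\sHom_A(GX,GY[n]),\qquad X,Y\in\cH.
\]
For simple $X$ and $Y$ they are bijective for all $n\ge0$. By the five lemma
and induction on length, they are always surjective for $n=0$ and bijective
for $n\ge1$. In particular $\Ext^1_\cH(X,Y)\cong\Ext^1_A(GX,GY)$. So the
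objects of $\stmod A$ isomorphic to some $GX$ are closed under extensions,
and hence they exhaust $\stmod A$.

Choose $X_i\in\cH$ with a stable isomorphism $S_i\to GX_i[1]$. It comes from
an exact sequence $0\to X_i\to P_i\to L_i\to0$ in $\cH$, and $GP_i$ is
projective. Therefore $\Ext^1_\cH(P_i,-)=0=\Ext^1_\cH(-,P_i)$. Thus
$\bigoplus P_i$ is a projective generator of $\cH$ which is also injective.
It follows that $\cH\simeq\mod B$ with $B$ selfinjective and $l(B)=r$. The
functor $G$ is exact and preserves projectives, so it is given by a bimodule
which is projective on both sides. The induced triangle functor
$\stmod B\to\stmod A$ is dense and bijective on $\Ext^1$, so it is an
equivalence. No $L_i$ is projective, since $GL_i\cong S_i$ is not.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $A$ be an indecomposable $k$-algebra with an exact lift, and let $\Gamma$
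be any $k$-algebra with $\stmod\Gamma\simeq\stmod A$. Then $\Gamma$ has
exactly $l(A)$ non-projective simple modules.
\end{theorem}

\begin{proof}
If $\rad^2A=0$, then the symmetric algebra $A$ is Morita equivalent to
$k[x]/(x^2)$. So $\stmod\Gamma$ has just one indecomposable object, and
$\Gamma$ has just one non-projective simple module.

Assume that $\rad^2A\ne0$. By Reiten's theorem, $\Gamma$ is the product of a
semisimple algebra and a selfinjective algebra with no block of Loewy length
at most two; see \cite{Re} and \cite[Chapter X]{ARS}. Stable equivalences
between selfinjective algebras of this kind preserve simple-minded systems
\cite{KoL}. So the non-projective simple $\Gamma$-modules correspond to a
simple-minded system in $\stmod A$. By Proposition~\ref{sms} and
Theorem~\ref{morita}, this system has $l(A)$ elements.
\end{proof}

The proof also shows that all simple-minded systems in $\stmod A$ have the
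same cardinality.

\section{Blocks with abelian defect groups}

In this section $k$ has characteristic $p>0$, and $\cO$ is its ring of Witt
vectors. A group algebra over $\cO$ is never an exact lift, since its generic
fibre is semisimple. We use a different lift.

\begin{proposition}\label{twisted}
Let $P\ne1$ be a finite abelian $p$-group, let $I$ be a finite $p'$-group
acting on $P$, and let $\alpha$ be a $2$-cocycle of $I$ with values in
$k^\times$. Then the twisted group algebra $k_\alpha(P\rtimes I)$ has an
exact lift.
\end{proposition}

\begin{proof}
Write $P=P_1\times\dots\times P_s$ with each $P_i$ stable under $I$ and
homocyclic, say of exponent $q_i$ and rank $r_i$ \cite[Theorem 5.2.2]{Go}.
Let $V_i$ be an $I$-stable complement of $\rad^2kP_i$ in $\rad kP_i$, and put
$V=\bigoplus V_i$. Let $U_i\subseteq\Sym^{q_i}V_i$ be the span of the powers
$x^{q_i}$ with $x\in V_i$. It is $I$-stable, and it is spanned by the
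$q_i$-th powers of a basis of $V_i$. These powers vanish in $kP_i$. Comparing
dimensions, we obtain an $I$-equivariant isomorphism
\[
\Sym V/(U_1,\dots,U_s)\cong kP.
\]
This makes $kP$ a graded algebra. Its socle is the component of degree
$d=\sum r_i(q_i-1)>0$.

Since $|I|$ is invertible in $\cO$, each $V_i$ lifts to an $\cO I$-lattice
$\wt V_i$, and $U_i$ lifts to an $I$-stable direct summand $\wt U_i$ of
$\Sym^{q_i}\wt V_i$. Put
\[
\wt C=\Sym\Bigl(\bigoplus\wt V_i\Bigr)\big/(\wt U_1,\dots,\wt U_s).
\]
The union of bases of the $\wt U_i$ reduces to a regular sequence in
$\Sym V$. In each degree its Koszul complex is therefore a bounded complex of
free $\cO$-modules of finite rank, whose reduction has homology only in
position zero. Hence $\wt C$ is free over $\cO$. So it is a graded lift of
$kP$, on which $I$ acts.

The component $\wt C_d$ has rank one. The character of $I$ on it is trivial
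modulo $p$, because the socle of $kP$ is spanned by the sum of the elements
of $P$. As $I$ is a $p'$-group, this character is trivial. So the projection
$\mu\colon\wt C\to\wt C_d\cong\cO$ is an $I$-invariant symmetrizing form.

We may assume that $\alpha$ is normalized. Let $\wt\alpha$ be its
Teichm\"uller lift, and form the crossed product
$\wt A=\bigoplus_{g\in I}\wt C\hat g$, with $\hat gx=g(x)\hat g$ and
$\hat g\hat h=\wt\alpha(g,h)\widehat{gh}$. This is a lift of
$k_\alpha(P\rtimes I)$, graded with all $\hat g$ in degree zero. Put
$\lambda(x\hat g)=\mu(x)$ for $g=1$, and $\lambda(x\hat g)=0$ otherwise. This
is a trace form, since $\mu$ is invariant and
$\wt\alpha(g,g^{-1})=\wt\alpha(g^{-1},g)$. It pairs $\wt C\hat g$ perfectly
with $\wt C\widehat{g^{-1}}$, and it vanishes outside degree $d$. Hence the
lift is exact.
\end{proof}

For a block $B$ of a finite group algebra over $k$, let $\mathrm k(B)$ be the
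number of its ordinary irreducible characters. Recall that
$\mathrm k(B)=\dim Z(B)$.

\begin{theorem}\label{blocks}
Let $B$ be a block with abelian defect group $P\ne1$, and let $b$ be its
Brauer correspondent.
\begin{itemize}
\item[(a)] Every $k$-algebra stably equivalent to $b$ has exactly $l(b)$
non-projective simple modules.
\item[(b)] If $B$ and $b$ are stably equivalent, then $l(B)=l(b)$. That is,
Alperin's weight conjecture holds for $B$.
\item[(c)] If $B$ and $b$ are stably equivalent of Morita type, then also
$\mathrm k(B)=\mathrm k(b)$.
\end{itemize}
\end{theorem}

\begin{proof}
By K\"ulshammer's theorem \cite{Ku}, the block $b$ is Morita equivalent to a
twisted group algebra $k_\alpha(P\rtimes I)$, where the $p'$-group $I$ is the
inertial quotient. So (a) follows from Proposition~\ref{twisted} and
Theorem~\ref{main}. The algebra $B$ is symmetric, indecomposable and not
simple. Hence (b) follows from (a), and (c) from Theorem~\ref{morita}.
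\end{proof}

\begin{corollary}
Let $B$ be a block with abelian defect group $P\ne1$ and Brauer correspondent
$b$. Then $l(B)=l(b)$ and $\mathrm k(B)=\mathrm k(b)$ in each of the
following cases.
\begin{itemize}
\item[(a)] $P\cong C_p\times C_p$.
\item[(b)] The inertial quotient acts freely on $P\setminus\{1\}$.
\item[(c)] $B$ is a principal block and $P$ has rank two.
\end{itemize}
\end{corollary}

\begin{proof}
In each case $B$ and $b$ are stably equivalent of Morita type. For (b) this
is Puig's theorem \cite{Pu}. For (a) and (c) it is due to Rouquier
\cite[6.3]{Ro1}; see \cite[Appendix]{Li} and \cite{KeL} for non-principal
blocks in case (a).
\end{proof}

Some blocks with non-abelian defect groups are covered as well.

\begin{example}
Let $B$ be a block of weight $w>0$ of a symmetric group. By \cite{EK2}, it is
derived equivalent to the reduction of a Turner double. This is a graded
ring, free of finite rank over $\mathbb Z$, with a symmetrizing form
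concentrated in degree $2w$ \cite{EK1}. A derived equivalence between
symmetric algebras preserves the number of simple modules and induces a
stable equivalence \cite{Ri}. By Theorem~\ref{main}, every algebra stably
equivalent to $B$ has $l(B)$ non-projective simple modules.
\end{example}

\section{Repetitive algebras}

Let $T(\la)=\la\oplus D\la$ be the trivial extension of $\la$, graded with
$D\la$ in degree one. Then $\mod\widehat\la$ is the category of graded
$T(\la)$-modules \cite{H}, and $l(T(\la))=l(\la)$. Algebras with isomorphic
repetitive algebras need not be derived equivalent \cite{La}. So the
following result is not a consequence of derived invariance.

\begin{corollary}\label{rep}
Let $\la$ be an indecomposable $k$-algebra which has a lift.
\begin{itemize}
\item[(a)] Every algebra stably equivalent to $T(\la)$ has exactly $l(\la)$
non-projective simple modules.
\item[(b)] Let $\Gamma$ be a $k$-algebra. Suppose that a graded
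$T(\la)$-$T(\Gamma)$-bimodule, projective on both sides, induces an
equivalence $\stmod\widehat\Gamma\to\stmod\widehat\la$. Then
${\bf D}^b(\la)$ and ${\bf D}^b(\Gamma)$ have isomorphic Grothendieck groups.
\end{itemize}
\end{corollary}

\begin{proof}
If $\wt\la$ is a lift of $\la$, then $\wt\la\oplus\Hom_\cO(\wt\la,\cO)$ is a
graded lift of $T(\la)$. The form $(x,\xi)\mapsto\xi(1)$ is symmetrizing and
concentrated in degree one. So the lift is exact, and (a) follows from
Theorem~\ref{main}.

In (b), the unit and the counit of the adjunction given by the bimodule are
stable isomorphisms at all graded modules, and in particular at the simple
modules. By induction on length they are stable isomorphisms at all ungraded
modules. So $T(\Gamma)$ is stably equivalent to $T(\la)$. Since $T(\Gamma)$
has no simple projective module, (a) gives $l(\Gamma)=l(\la)$.
\end{proof}

In characteristic zero every algebra has a lift, with $\cO=k[[t]]$. In
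characteristic $p$, lifts exist for monomial algebras and incidence algebras.
They also exist when the third Hochschild cohomology group vanishes, for
instance in global dimension at most two. Without a lift we obtain only a
congruence.

\begin{proposition}
Let $k$ have odd characteristic $p$. Let $A$ be an indecomposable
$k$-algebra with a symmetrizing form $\lambda$ and a derivation $\partial$
such that $\partial(A)\subseteq\rad A$ and $\lambda\circ\partial=\lambda$.
Then the number of non-projective simple modules of any algebra stably
equivalent to $A$ is congruent to $l(A)$ modulo $p$.
\end{proposition}

\begin{proof}
The form $\lambda$ vanishes on idempotents by (\ref{idem}), so $A$ is not
simple. As in the proof of Theorem~\ref{main}, Propositions~\ref{sms} and
\ref{ext} reduce us to comparing $l(A)$ and $l(B)$ for a stable extension
$A\subseteq B$. By Lemma~\ref{form}, Theorem~\ref{torus} applies with $F=k$.
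Now use Lemma~\ref{count}.
\end{proof}

This applies to $T(\la)$ for every indecomposable $\la$, with $\partial$ the
projection onto $D\la$. We do not know whether Corollary~\ref{rep} holds for
algebras in characteristic $p$ which have no lift.

\end{document}
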